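\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linktocpage=true]{hyperref}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\id}{id}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Dgr}{\mathcal{D}^{\mathrm{gr}}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
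\newcommand{\cT}{\mathcal{T}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\pX}{\mathbf{p}X}
\newcommand{\oL}{\otimes^{\mathbf{L}}}

\begin{document}
\title[Telescope conjecture over noncommutative local artinian rings]{Telescope conjecture over noncommutative\\ local artinian rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the telescope conjecture fails for the derived category of the local algebra $k\langle x,y\rangle/(x^2,y^2,xy)$ over any field $k$. Its dimension, four, is the least possible. More generally, let $R$ be a finite dimensional local monomial algebra which is quadratic, or has radical cube zero, or is a truncated free algebra. We prove that the representations of a finite quiver over $R$ satisfy the telescope conjecture if and only if $R$ is commutative. Both results come from a criterion that produces, from a single finite dimensional module, a nonzero smashing subcategory with no nonzero compact object.
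\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
A compactly generated triangulated category satisfies the \emph{stable telescope conjecture} if each of its smashing subcategories is generated by compact objects. The \emph{telescope conjecture for t-structures} is the stronger statement that all homotopically smashing t-structures are compactly generated. For derived categories of rings, the two basic positive cases are commutative noetherian rings \cite{Nee,HN} and hereditary rings \cite{KS,AH}. Path algebras $RQ$ over a commutative noetherian ring $R$ combine the two, and were studied by Antieau and Stevenson \cite{AS} and by Sabatini \cite{Sab}.

Hrbek and Sabatini proved the conjecture for t-structures in $\cD(RQ)$ whenever $R$ is commutative artinian and $Q$ is a finite quiver \cite[Corollary 3.7]{HS}. The reason is that, for local $R$, the radical has no effect on the problem: the homotopically smashing t-structures are in bijection with those over the residue field \cite[Theorem 3.6]{HS}. One might expect the same without commutativity. Any local artinian ring is a finite extension of copies of its simple module, it has no nontrivial idempotent ideals, and finite dimensional local algebras are derived simple \cite{Wie}.

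The counterexamples in the literature are of a different nature. Keller's \cite{KelS} comes from an idempotent ideal in a non-noetherian ring, and so does the recent smooth example of Frolov \cite{Fro}. The latter paper also announces a smooth and proper counterexample, proposed by Efimov \cite[Theorem 1.3]{Fro}.

We show that the expectation is false already for a local algebra of dimension four. Call a smashing subcategory \emph{compactless} if it is nonzero and contains no nonzero compact object. Throughout, $k$ is an arbitrary field.

\begin{mainthm}[Theorem \ref{Four}]\label{ThmA}
Let $\Lambda=k\langle x,y\rangle/(x^2,y^2,xy)$.
\begin{enumerate}
\item The category $\cD(\Lambda)$ has at least $2^{\aleph_0}$ compactless smashing subcategories. The quotient by one of them is the derived category of a free graded algebra on countably many generators.
\item Every $k$-algebra of dimension at most three satisfies the telescope conjecture for t-structures.
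\end{enumerate}
Hence four is the least dimension of a counterexample to either form of the conjecture.
\end{mainthm}

For $k=\mathbb{F}_2$ this is a ring with sixteen elements. In several standard classes of local algebras, commutativity turns out to be exactly the condition under which the theorem of Hrbek and Sabatini holds.

\begin{mainthm}[Theorem \ref{Dich}]\label{ThmB}
Let $R=k\langle x_1,\ldots,x_d\rangle/I$ be finite dimensional, where $I$ is generated by monomials of length at least two. Assume that $I$ is generated in length two, or contains all monomials of length three, or is a power of $(x_1,\ldots,x_d)$. For any nonempty finite quiver $Q$, the following are equivalent:
\begin{enumerate}
\item $R$ is commutative;
\item $\cD(RQ)$ satisfies the telescope conjecture for t-structures;
\item $\cD(RQ)$ satisfies the stable telescope conjecture.
\end{enumerate}
If they fail, then $\cD(R)$ has a compactless smashing subcategory.
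\end{mainthm}

The phenomenon is not tied to monomial relations. Over an algebraically closed field, a \emph{general} local algebra with Hilbert function $(1,2,2)$ is also a counterexample (Theorem \ref{Generic}). All these results follow from one criterion, in which the lower index $j$ denotes the internal degree.

\begin{mainthm}[Theorem \ref{Crit}]\label{ThmC}
Let $A\neq k$ be a finite dimensional connected graded algebra, and let $\lambda>0$ be such that $\Tor_n^A(k,k)_j=0$ for $j>\lambda n$. Suppose that a nonzero finite dimensional graded module $X$ satisfies
\[\bigoplus_{n\geq0}\ \bigoplus_{j\leq\lambda(1-n)}\Ext^n_A(X,X)_j=k\cdot\id_X.\]
Then $\cD(A)$ has a compactless smashing subcategory.
\end{mainthm}

The proof uses the Koszul dual $T$ of the derived endomorphism algebra of $X$ and the universal deformation of $X$ over $T$. These constructions are standard in Koszul duality \cite{KelD} and in derived noncommutative deformation theory \cite{ELO,Boo}. In general they describe only a formal neighbourhood of $X$. The new point is that, under our hypothesis, they embed the whole unbounded category $\cD(T)$ into $\cD(A)$. Convergence is controlled by mixing the cohomological and internal degrees, a device familiar from \cite{BGS}. Compact objects are then excluded by Nakayama's lemma, as in \cite{KelS}.

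\subsection*{Structure of the paper}
\textbf{Section \ref{Sec1}} fixes the terminology and collects some lemmas on smashing subcategories and bigraded dg modules. \textbf{Section \ref{Sec2}} proves Theorem \ref{ThmC}. In \textbf{Section \ref{Sec3}} we construct modules satisfying its hypothesis and deduce Theorems \ref{ThmA} and \ref{ThmB}. \textbf{Section \ref{Sec4}} gives further examples and states what remains open.

\section{Preliminaries}\label{Sec1}
Modules are left modules unless stated otherwise. Unadorned tensor products are over $k$, and $(-)^*=\Hom_k(-,k)$. For a dg algebra $B$, we write $\cD(B)$ for its unbounded derived category; see \cite{KelD} for semifree resolutions and derived functors.

\subsection{Smashing subcategories}
A localizing subcategory $\cS$ of a compactly generated triangulated category $\cT$ is \emph{smashing} if its inclusion has a right adjoint and $\cS^\perp$ is closed under coproducts. The adjoint always exists when $\cS$ is the localizing subcategory $\Loc(\mathcal C)$ generated by a set $\mathcal C$. Smashing subcategories are the aisles of the stable homotopically smashing t-structures \cite[Theorem A]{Kra}, so the conjecture for t-structures implies the stable one.

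\begin{rem}\label{Adj}
We use the following standard fact. Let $F\colon\cT'\to\cT$ be a fully faithful exact functor between triangulated categories with coproducts. Suppose that $F$ preserves coproducts and has a left adjoint $G$. Then $\cS=\ker G$ is smashing, $\cS^\perp$ is the essential image of $F$, and $\cT/\cS\simeq\cT'$. In particular, $F$ is an equivalence if and only if $\cS=0$.
\end{rem}

A ring $A$ is a \emph{retract} of a ring $B$ if there are ring homomorphisms $\iota\colon A\to B$ and $\pi\colon B\to A$ with $\pi\iota=\id_A$.

\begin{lem}\label{Retract}
Let $A$ be a retract of $B$, and let $\cS\subseteq\cD(A)$ be a compactless smashing subcategory. Then $\cD(B)$ fails the stable telescope conjecture. If $\ker\pi$ is nilpotent, then $\cD(B)$ has a compactless smashing subcategory.
\begin{proof}
The right adjoint $\Gamma\colon\cD(A)\to\cS$ preserves coproducts, so $\cS=\Loc(\Gamma A)$. Put $\cS'=\Loc(B\oL_A\Gamma A)$. An object lies in $(\cS')^\perp$ exactly when its restriction to $A$ lies in $\cS^\perp$. Hence $\cS'$ is smashing.

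The functor $A\oL_B-$ sends the generator of $\cS'$ to $\Gamma A\neq0$, so it maps $\cS'$ into $\cS$. It preserves compactness, and therefore kills every compact object of $\cS'$. Thus these objects do not generate $\cS'$. If $\ker\pi$ is nilpotent, the functor kills no nonzero perfect complex, as one sees on the top cohomology. In that case $\cS'$ is compactless.
\end{proof}
\end{lem}

\subsection{Bigraded dg modules}
A \emph{bigraded complex} is a space $M=\bigoplus_{n,j\in\bZ}M^n_j$ with a differential of bidegree $(1,0)$. We call $n$ the cohomological degree and $j$ the internal degree. Only $n$ contributes to signs. For a bigraded dg algebra $B$, let $\Dgr(B)$ be the derived category of bigraded dg modules. Forgetting the internal degree gives a functor $\Dgr(B)\to\cD(B)$ which detects zero objects and commutes with derived tensor products.

A connected graded algebra $A=k\oplus A_1\oplus A_2\oplus\cdots$ is placed in cohomological degree zero, and we write $\m=A_{\geq1}$. The space $\Ext^n_A(M,N)_j$ consists of the classes that raise the internal degree by $j$. For example, $\Ext^n_A(k,k)_{-j}$ is dual to $\Tor_n^A(k,k)_j$.

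\begin{defn}
Fix a rational number $\mu>0$. An element of bidegree $(n,j)$ has \emph{weight} $n+j/\mu$. A bigraded complex is \emph{w-bounded} if the weights occurring in its cohomology are bounded above.
\end{defn}

Differentials have weight $1$. The possible weights form a discrete subgroup of $\mathbb Q$, so the cohomology of a w-bounded complex is either zero or has a largest weight.

\begin{lem}\label{Tensor}
Let $A$ be connected graded with $\Tor_n^A(k,k)_j=0$ for $j>\mu n$. If $M$ and $N$ are w-bounded complexes of graded right and left $A$-modules, then $M\oL_AN$ is w-bounded.
\begin{proof}
Compute the derived tensor product by the bar complex $\bigoplus_{s\geq0}M\otimes(\m[1])^{\otimes s}\otimes N$. Filter it by the total internal degree of the middle factors. This filtration is increasing, exhaustive and starts at zero. The terms of the differential which use the action on $M$ or $N$ strictly lower it. So the $j$-th subquotient has cohomology $H(M)\otimes\Tor^A_*(k,k)_j\otimes H(N)$. The middle factor has weights $-n+j/\mu\leq0$, which gives a bound independent of $j$.
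\end{proof}
\end{lem}

The next statement is a form of Nakayama's lemma. It holds equally for left modules.

\begin{lem}\label{Nak}
Let $T=k\oplus T_+$ be a bigraded dg algebra, where $T_+$ is a dg ideal concentrated in negative weights. Let $M$ be a w-bounded right dg $T$-module.
\begin{enumerate}
\item The complex $M\oL_Tk$ is w-bounded.
\item If $M\oL_Tk=0$, or if $M$ has no nonzero morphism in the derived category to any bigraded shift of $k$, then $M$ is acyclic.
\item If $H(M\oL_Tk)$ is finite dimensional, then $M$ is quasi-isomorphic to a semifree module of finite rank.
\end{enumerate}
\begin{proof}
We may assume that $H(M)\neq0$. Let $c$ be its largest weight. The bar complex $\bigoplus_{s\geq0}M\otimes(T_+[1])^{\otimes s}$ computes $M\oL_Tk$ and contains $M$. Since $T_+[1]$ has weights $<-1$, filtering by $s$ shows that the quotient by $M$ has cohomology in weights $<c-1$. This proves (1), and shows that $H(M)\to H(M\oL_Tk)$ is injective in weight $c$.

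Now (2) follows, because the morphisms from $M$ to the shifts of $k$ form the bigraded dual of $H(M\oL_Tk)$.

For (3), a nonzero class of weight $c$ gives a map from a shift of $T$ to $M$ which stays nonzero after applying $-\oL_Tk$. Its cone $M'$ is w-bounded, and $\dim H(M'\oL_Tk)=\dim H(M\oL_Tk)-1$. We conclude by induction and (2).
\end{proof}
\end{lem}

\section{Smashing localizations from deformations}\label{Sec2}
In this section $A$, $\lambda$ and $X$ are as in Theorem \ref{ThmC}. We choose a rational number $\mu>\lambda$ such that the interval $(\lambda,\mu]$ contains no integer, and use it to define weights.

\subsection{The Koszul dual algebra}
Let $\pX\to X$ be a minimal graded free resolution. Let $\cE$ be its bigraded endomorphism dg algebra, and put $E=H(\cE)=\Ext^*_A(X,X)$.

\begin{lem}\label{Weights}
The weights occurring in $\pX$ are bounded above. We have $E=k\cdot\id_X\oplus E_+$, where $E_+$ is the part of weight $>1$. For each real number $c$, the part of $E$ of weight $\leq c$ is finite dimensional.
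\begin{proof}
The module $X$ is a finite extension of shifts of $k$, and $A$ is finite dimensional. So there is a constant $c_0$ such that $(\pX)^{-n}$ lives in internal degrees $\leq\lambda n+c_0$. This gives the first claim. It also shows that the weights of the finite dimensional space $\Ext^n_A(X,X)$ are at least $n(1-\lambda/\mu)-c_1$ for a constant $c_1$, which gives the last claim.

Finally, let $n\geq0$ and $j$ be integers with $n+j/\mu\leq1$. Then $j\leq\lambda(1-n)$: this is clear for $n\geq1$, and holds for $n=0$ by the choice of $\mu$. The second claim now follows from the hypothesis on $X$.
\end{proof}
\end{lem}

Fix a homogeneous basis $(e_i)$ of $E_+$, and let $(n_i,j_i)$ be the bidegree of $e_i$. Let $T=k\langle t_i\rangle$ be the free algebra on generators $t_i$ of bidegree $(1-n_i,-j_i)$, with augmentation ideal $T_+$. By Lemma \ref{Weights}, the generators have negative weight, and only finitely many monomials have weight above any given bound.

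\begin{prop}\label{MC}
There is a differential on the algebra $T$ with $d(T_+)\subseteq T_+^2$, and a formal sum
\[\tau=\sum_{w\neq1}r_w\otimes w,\qquad r_w\in\cE,\]
indexed by the monomials of $T$, with the following properties. The element $\tau$ has bidegree $(1,0)$, it satisfies $d\tau+\tau^2=0$, and $r_{t_i}$ is a cocycle representing $\pm e_i$.
\begin{proof}
By Kadeishvili's theorem \cite{Kad} (see also \cite[\S3.3]{KelA}), the cohomology $E$ has an $A_\infty$-structure $(m_s)$ with $m_1=0$, and there is an $A_\infty$-morphism $E\to\cE$ whose linear term chooses representing cocycles. The construction can be carried out with maps preserving the internal degree. The operation $m_s$ has weight $2-s$, so it sends $E_+^{\otimes s}$ into weights $>2$. Thus $E_+$ is a non-unital $A_\infty$-subalgebra.

Let $C=\bigoplus_{s\geq0}(E_+[1])^{\otimes s}$ be its bar construction. The restricted morphism $E_+\to\cE$ amounts to a twisting cochain. This is an element $\tau$ of bidegree $(1,0)$ in the convolution dg algebra $\Hom_k(C,\cE)$ which vanishes on $k\subseteq C$ and satisfies $d\tau+\tau^2=0$.

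By Lemma \ref{Weights}, the coalgebra $C$ is finite dimensional in each bidegree. Its bigraded dual is therefore the free algebra $T$, and the dual differential lands in $T_+^2$ because $m_1=0$. Under this identification, homogeneous elements of $\Hom_k(C,\cE)$ are homogeneous formal sums $\sum r_w\otimes w$.
\end{proof}
\end{prop}

\subsection{The universal deformation}
A homogeneous formal sum acts on $\pX\otimes T$ by the rule $(r\otimes w)(m\otimes a)=\pm r(m)\otimes wa$, with the Koszul sign. Only finitely many terms are nonzero on a given element, because the weights of the $r_w$ tend to infinity while those of $\pX$ are bounded above. The action commutes with the left action of $A$ and the right action of $T$. Since $d\tau+\tau^2=0$, we obtain a bigraded dg $A$-$T$-bimodule
\[U=(\pX\otimes T,\ d+\tau).\]

\begin{lem}\label{Perfect}
As a right dg $T$-module, $U$ is semifree, w-bounded, and homotopy equivalent to a semifree module of finite rank. Moreover, $U\otimes_Tk=\pX$.
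\begin{proof}
The last claim and w-boundedness are clear from the construction. Let $U_{\geq c}$ be the $T$-submodule generated by the elements of $\pX$ of weight at least $c$. The differential of $\pX$ and all the $r_w$ strictly raise weights. So the $U_{\geq c}$ are dg submodules, and the successive quotients are direct sums of shifts of $T$. They vanish for $c\gg0$ and exhaust $U$, so $U$ is semifree. Thus $H(U\oL_Tk)=X$ is finite dimensional, and Lemma \ref{Nak}(3) applies.
\end{proof}
\end{lem}

Let $U^\vee=\Hom_{T^{\mathrm{op}}}(U,T)$ be the bigraded dual, a dg $T$-$A$-bimodule. As a left $T$-module it is homotopy equivalent to a semifree module of finite rank, so it is w-bounded. By Lemma \ref{Perfect}, the natural $A$-linear map $U\otimes_TM\to\Hom_T(U^\vee,M)$ is a quasi-isomorphism for every dg $T$-module $M$. Hence the functor
\[F=U\otimes_T-\colon\cD(T)\longrightarrow\cD(A)\]
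preserves coproducts and has the left adjoint $G=U^\vee\oL_A-$. The same formulas define an adjunction between $\Dgr(T)$ and $\Dgr(A)$. In both settings the counit is obtained by tensoring with the evaluation map of bigraded $T$-bimodules
\[\mathrm{ev}\colon U^\vee\oL_AU\longrightarrow T.\]

\begin{prop}\label{FF}
The map $\mathrm{ev}$ is a quasi-isomorphism. Thus $F$ is fully faithful, both on $\cD(T)$ and on $\Dgr(T)$.
\begin{proof}
We first work in the bigraded categories, and show that $F$ induces an isomorphism
\begin{equation}\label{ExtIso}
\Ext_T^*(k,k)\longrightarrow\Ext_A^*(X,X).
\end{equation}
The left module $T_+=\bigoplus_iTt_i$ is semifree, since $dt_i$ is a $T_+$-linear combination of generators of larger weight. So the cone of $T_+\to T$ is a semifree resolution of $k$. Applying $\Hom_T(-,k)$ to it gives a complex with zero differential. It follows that $\Ext^*_T(k,k)$ has a basis consisting of the identity and the classes of the extensions
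\[0\longrightarrow kt_i\longrightarrow T\Big/\Big(T_+^2+\sum_{h\neq i}kt_h\Big)\longrightarrow k\longrightarrow0.\]
The functor $F$ sends the middle term to $\pX\oplus(\pX\otimes t_i)$ with differential $d+r_{t_i}\otimes t_i$. The resulting extension has class $\pm e_i$. Hence \eqref{ExtIso} sends a basis to a basis.

Let $K$ be the cone of $\mathrm{ev}$. It is w-bounded by Lemma \ref{Tensor}. The left $T$-module $K\oL_Tk$ is the cone of the counit $GF(k)\to k$, and it is w-bounded by Lemma \ref{Nak}(1). By adjunction and \eqref{ExtIso}, it has no nonzero morphism to any shift of $k$. Lemma \ref{Nak}(2) gives $K\oL_Tk=0$. The same lemma, applied to $K$ as a right module, shows that $K$ is acyclic. This remains true after forgetting the internal degree.
\end{proof}
\end{prop}

\begin{thm}\label{Crit}
The subcategory $\cS=\ker G\subseteq\cD(A)$ is a nonzero smashing subcategory with $\cD(A)/\cS\simeq\cD(T)$ and $X\in\cS^\perp$. Any smashing subcategory whose right orthogonal contains $X$ has no nonzero object with cohomology bounded above. In particular, $\cS$ is compactless.
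\begin{proof}
By Proposition \ref{FF} and Remark \ref{Adj}, the subcategory $\cS$ is smashing with quotient $\cD(T)$, and $X\cong F(k)$ lies in $\cS^\perp$.

Let $N$ be a complex whose top nonzero cohomology is $H^b(N)$. Since $\m$ is nilpotent, $H^b(N)$ has $k$ as a quotient and $X$ has $k$ as a submodule. The composite
\begin{equation}\label{Top}
N\longrightarrow H^b(N)[-b]\longrightarrow k[-b]\longrightarrow X[-b]
\end{equation}
is nonzero on cohomology. This proves the second assertion.

It remains to show that $\cS\neq0$. Suppose that $\cS=0$. Then $G$ also kills no nonzero object of $\Dgr(A)$, so $F\colon\Dgr(T)\to\Dgr(A)$ is an equivalence. The object $F(T)$ is then compact and nonzero. It is represented by a minimal complex
\[P=(P^a\to\cdots\to P^b),\qquad P^a\neq0\neq P^b,\]
of finitely generated graded free $A$-modules. Its bigraded endomorphism algebra in $\Dgr(A)$ is isomorphic to that of $T$, so it lives in weights $\leq0$.

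Choose homogeneous bases of the terms of $P$, basis elements $v\in P^a$ and $v'\in P^b$, and a nonzero element $z$ in the top degree $\ell\geq1$ of $A$. Define $A$-linear maps $\varphi,\psi\colon P\to P$ by
\[\varphi(v)=v',\qquad\psi(v')=zv,\]
and by zero on all other basis elements. The map $\varphi$ is a cocycle because it goes from the first term to the last. It is not null-homotopic, since it is nonzero modulo $\m$ and $P$ is minimal. The map $\psi$ is a cocycle because $P$ is minimal and $\m z=z\m=0$. It is nonzero on cohomology, since $v'$ is a cocycle and $P^a$ contains no nonzero boundary. But $\wt\varphi+\wt\psi=\ell/\mu>0$, so one of these two classes has positive weight. This is a contradiction.
\end{proof}
\end{thm}

\begin{rem}
The failure is also visible inside $\cD^{\geq0}(A)$. The subcategory $\cS^\perp$ is definable \cite{Kra}, so $\mathcal V=\cS^\perp\cap\cD^{\geq0}(A)$ is definable and cosuspended. It is therefore the coaisle of a homotopically smashing t-structure \cite[Proposition 2.2]{HS}. By \eqref{Top}, the compact objects of its aisle lie in $\cD^{<0}(A)$, and so have no nonzero maps to $k$. However, $k\notin\mathcal V$, since $\Loc(k)=\cD(A)$ and $\cS\neq0$. Thus this t-structure is not compactly generated.
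\end{rem}

\section{Representations over monomial algebras}\label{Sec3}
In Subsections \ref{SubTest} and \ref{SubFam}, $A$ is a finite dimensional connected graded algebra generated by $A_1$, whose top nonzero degree is $\ell\geq2$.

\subsection{Construction of modules}\label{SubTest}
The first hypothesis of Theorem \ref{ThmC} always holds with $\lambda=(\ell+1)/2$.

\begin{lem}\label{Slope}
We have $\Tor_n^A(k,k)_j=0$ for $j>n(\ell+1)/2$.
\begin{proof}
Let $P_\bullet$ be the minimal graded free resolution of $k$, and let $a_n$ be the largest degree of a generator of $P_n$. The syzygy $\Omega^{n+1}k\subseteq P_n$ vanishes above degree $s=a_n+\ell$. So $P_{n+1}$ is generated in degrees $\leq s$, and $\Omega^{n+2}k$ agrees with $P_{n+1}$ in degrees $>s$. Since $A_1$ generates $A$, the module $(P_{n+1})_{>s}$ is generated in degree $s+1$. Therefore $a_{n+2}\leq a_n+\ell+1$. The claim follows from $a_0=0$ and $a_1=1$.
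\end{proof}
\end{lem}

\begin{defn}
A pair $(p,q)\in A_{\ell-1}\times A_1$ is \emph{admissible} if $pq\neq0$ and there is a homomorphism of left $A$-modules
\[\eta\colon\m\longrightarrow Aq\otimes pA_1\quad\text{with}\quad\eta(w)=q\otimes pw\ \text{ for all }w\in A_1.\]
Here $A$ acts on the first tensor factor. For such a pair we define the graded module
\[X(p,q)=(pA_1)^*\oplus Aq.\]
The first summand is placed in degree $0$, the second is a submodule with its usual grading, and $a\cdot\phi=(\id\otimes\phi)(\eta(a))$ for $a\in\m$ and $\phi\in(pA_1)^*$.
\end{defn}

The action is associative because $\eta$ is $A$-linear. For $w\in A_1$ it reads
\begin{equation}\label{Action}
w\cdot\phi=\phi(pw)\,q.
\end{equation}

\begin{prop}\label{Test}
Let $(p,q)$ be admissible and $X=X(p,q)$.
\begin{enumerate}
\item The module $X$ is generated by $X_0$, and its homogeneous endomorphisms of degree $\leq0$ are scalars.
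\item For $n\geq1$, the graded space $\Ext^n_A(X,X)$ is a quotient of a direct sum of copies of $\Ext^n_A(k,\m q)$.
\end{enumerate}
\begin{proof}
(1) Since $pq\neq0$, there is $\phi_0\in X_0$ with $\phi_0(pq)=1$, and then $q\cdot\phi_0=q$. So $X_0$ generates $X$, and there are no nonzero endomorphisms of negative degree. Let $f$ have degree zero. After subtracting a scalar, it vanishes on $X_1=kq$. Then $A_1f(X_0)=0$, and \eqref{Action} gives $f(X_0)=0$.

(2) The inclusion $Aq\to X$ factors through a projective module, as it is the restriction of the map $A\to X$, $1\mapsto\phi_0$.

Dually, the projection $X\to X/\m q$ factors through an injective module. To see this, choose $\theta\in X^*$ vanishing outside degree $\ell$ with $\theta(pq)=1$. Consider the $A$-linear composite
\[X\longrightarrow A^*\longrightarrow(pA)^*,\qquad m\longmapsto\big(a\mapsto\theta(am)\big).\]
Its kernel is graded and contains $\m q=X_{\geq2}$ for degree reasons. The composite is injective on $X_1$ because $\theta(pq)=1$, and on $X_0$ because $\theta(pw\cdot\phi)=\phi(pw)$. Since $pA=kp\oplus pA_1$ has the same dimension as $X/\m q$, the composite identifies $(pA)^*$ with $X/\m q$.

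Now let $\xi\in\Ext^n_A(X,X)$ with $n\geq1$. By the first factorization, $\xi$ restricts to zero on $Aq$, so it comes from a class $\xi'\in\Ext^n_A(X/Aq,X)$. By the second, $\xi'$ maps to zero in $\Ext^n_A(X/Aq,X/\m q)$, so it comes from $\Ext^n_A(X/Aq,\m q)$. Finally, $X/Aq$ is a direct sum of copies of $k$ in degree zero.
\end{proof}
\end{prop}

\subsection{Two families of algebras}\label{SubFam}
When $\ell=2$, a pair $(p,q)$ with $pq\neq0$ is admissible exactly when the rule
\begin{equation}\label{Rule}
vw\longmapsto vq\otimes pw\qquad(v,w\in A_1)
\end{equation}
defines a linear map on $A_2$.

\begin{prop}\label{Cube}
Let $\ell=2$ and let $(p,q)$ be admissible. Suppose that no hyperplane of $A_1$ is the kernel of both $w\mapsto wq$ and $w\mapsto pw$. Then $X(p,q)$ satisfies the hypotheses of Theorem \ref{ThmC} with $\lambda=3/2$.
\begin{proof}
Put $X=X(p,q)$. The bound on $\Tor$ is Lemma \ref{Slope}. The module $\m q$ is concentrated in degree $2$. By Proposition \ref{Test}(2), if $n\geq1$ and $\Ext^n_A(X,X)_j\neq0$, then
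\[j\geq2-\tfrac32n>\tfrac32(1-n).\]
By Proposition \ref{Test}(1), it remains to exclude a nonzero endomorphism $f$ of degree one. Write $f(\phi)=\alpha(\phi)q$ for $\phi\in X_0$, and put $z=f(q)$. Then $\alpha\neq0$, since $X_0$ generates $X$. Applying $f$ to \eqref{Action} gives
\[\phi(pw)\,z=\alpha(\phi)\,wq\qquad(\phi\in X_0,\ w\in A_1).\]
Taking $w=p$ shows that $z\neq0$. It follows that $A_1q=kz$, and that $wq=0$ if and only if $pw=0$. This contradicts the assumption.
\end{proof}
\end{prop}

\begin{prop}\label{Trunc}
Let $A=k\langle x_1,\ldots,x_d\rangle/(x_1,\ldots,x_d)^{\ell+1}$ with $d,\ell\geq2$. Then $\cD(A)$ has a compactless smashing subcategory.
\begin{proof}
Put $N=\ell+1$ and $\lambda=N/2$. Take $p=x_1^{\ell-1}$ and $q=x_1$. We have $\m=\bigoplus_iAx_i$, and each $x_i$ has left annihilator $\m^\ell$. So $(p,q)$ is admissible. We check that $X=X(p,q)$ satisfies the hypothesis of Theorem \ref{ThmC}.

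Let $f$ be an endomorphism of degree $j$ with $0<j\leq\lambda$, so that $j<\ell$. The space $X_0$ has a basis dual to $px_1,\ldots,px_d$. As $d\geq2$, each basis element $\phi$ is killed by some $x_i$. This $x_i$ acts injectively on $X_j=(Aq)_j$, so $f(\phi)=0$. Hence $f=0$. Together with Proposition \ref{Test}(1), this settles the case $n=0$.

The description of $\m$ shows that $\Omega^2k$ is concentrated in degree $N$. Thus $\Omega^{2r}k$ is semisimple and concentrated in degree $rN$, and $\Omega^{2r+1}k$ is generated in degree $rN+1$. For $n\geq1$, Proposition \ref{Test}(2) shows that every internal degree $j$ occurring in $\Ext^n_A(X,X)$ occurs in $\Hom_A(\Omega^nk,\m q)$. If $n=2r+1$, then
\[j\geq2-(rN+1)>-rN=\lambda(1-n).\]
If $n=2r$, the homomorphisms land in $\soc(\m q)$, which lies in degree $\ell$. So
\[j=\ell-rN>\tfrac N2-rN=\lambda(1-n).\]
Now apply Lemma \ref{Slope} and Theorem \ref{Crit}.
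\end{proof}
\end{prop}

\subsection{Main results}

\begin{thm}\label{Dich}
Let $R$ and $Q$ be as in Theorem \ref{ThmB}. If $R$ is commutative, then $\cD(RQ)$ satisfies the telescope conjecture for t-structures. Otherwise $\cD(R)$ has a compactless smashing subcategory, and $\cD(RQ)$ fails the stable telescope conjecture.
\begin{proof}
The commutative case is \cite[Corollary 3.7]{HS}. Assume that $R$ is not commutative. It is a retract of $RQ$, through the map killing all arrows and all vertex idempotents but one. By Lemma \ref{Retract}, it suffices to find a compactless smashing subcategory of $\cD(R)$. If $I$ is a power of $(x_1,\ldots,x_d)$, this is Proposition \ref{Trunc}.

In the other two cases, choose distinct generators $x,y$ with $yx\neq0$. The subalgebra $A$ which they generate is a retract of $R$, through the map killing the other generators. This map has nilpotent kernel, so it suffices to treat $A$. If $I$ is generated in length two, finite dimensionality forces $x^2=y^2=0$. It also forces $xy=0$, since otherwise no power of $yx$ would vanish. Hence $\ell=2$ in both cases.

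The nonzero monomials form a basis of $A$. So, for $p,q\in\{x,y\}$, the rule \eqref{Rule} is well defined provided that
\begin{equation}\label{Rect}
vq\neq0\ \text{ and }\ pw\neq0\quad\Longrightarrow\quad vw\neq0\qquad\text{for all }v,w\in\{x,y\}.
\end{equation}

Suppose first that $x^2\neq0$, $y^2\neq0$ and $xy=0$, and take $p=q=x$. In \eqref{Rect}, the condition $pw\neq0$ forces $w=x$, so the implication holds. The map $w\mapsto wx$ is injective on $A_1$, so its kernel is not a hyperplane.

In all remaining cases take $(p,q)=(y,x)$. Implication \eqref{Rect} is trivial if $v=y$ or $w=x$. For $(v,w)=(x,y)$ it says that we are not in the previous case. If the kernel of $w\mapsto wx$ is a hyperplane of $A_1$, it is $kx$. If the kernel of $w\mapsto yw$ is a hyperplane, it is $ky$.

Thus Proposition \ref{Cube} applies in every case, and Theorem \ref{Crit} completes the proof.
\end{proof}
\end{thm}

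For the smallest of these algebras we can identify the quotient category.

\begin{thm}\label{Four}
Let $\Lambda=k\langle x,y\rangle/(x^2,y^2,xy)$, with basis $1,x,y,yx$.
\begin{enumerate}
\item There is a compactless smashing subcategory $\cS\subseteq\cD(\Lambda)$ with $\cD(\Lambda)/\cS\simeq\cD(T)$, where $T$ is the free graded algebra with zero differential on one generator of degree $1$ and, for each $m\geq1$, on $m$ generators of degree $-m$.
\item The category $\cD(\Lambda)$ has at least $2^{\aleph_0}$ compactless smashing subcategories.
\item Every $k$-algebra of dimension at most three satisfies the telescope conjecture for t-structures.
\end{enumerate}
\begin{proof}
(1) By the previous proof, Theorem \ref{Crit} applies to $X=X(y,x)\cong\Lambda/\Lambda y$. This is the uniserial module
\[k\xrightarrow{\ x\ }k\xrightarrow{\ y\ }k.\]
We compute the associated dg algebra $T$. We have $\Omega k=\Lambda x\oplus\Lambda y$, where $\Lambda y\cong k$ and $\Lambda x\cong\Lambda/\Lambda x$ up to a shift of the internal degree by one. By induction, $\Tor_n^\Lambda(k,k)$ has dimension $n+1$ and lies in internal degree $n$.

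The endomorphisms of $X$ are spanned by the identity and the map of degree $2$ from the top to the socle. Since $\Omega X=\Lambda y$, the space $\Ext^1_\Lambda(X,X)$ is the cokernel of $y\colon X\to\soc X$, which is zero. As $X$ has simple socle, there is an exact sequence $0\to X\to\Lambda^*\to k\to0$. Hence, for $n\geq2$, the space
\[\Ext^n_\Lambda(X,X)\cong\Ext^{n-1}_\Lambda(k,X)\cong\Ext^{n-2}_\Lambda(k,k)\]
has dimension $n-1$. This gives the stated numbers and degrees of the generators of $T$.

By Proposition \ref{Test}(2), every basis element of $E_+$ has bidegree $(n,j)$ with $n+j=2$. So the sum of the two degrees is $-1$ on each generator of $T$, and is negative on $T_+$. The differential raises this sum by one and takes values in $T_+$. It therefore vanishes on the generators.

(2) Let $u$ and $t$ be the generators of $T$ of degrees $1$ and $-1$. Let $\Pi$ be the infinite set of monic irreducible polynomials in $k[z]$ other than $z$. For $Z\subseteq\Pi$, let $\mathcal L_Z\subseteq\cD(T)$ consist of the objects on whose cohomology $f(ut)$ acts bijectively for all $f\in Z$. This is the right orthogonal of the shifts of the compact objects $\operatorname{cone}(f(ut)\colon T\to T)$. So its inclusion preserves coproducts and has a left adjoint. By Remark \ref{Adj}, there is a smashing subcategory $\cS_Z\supseteq\cS$ with $\cS_Z^\perp=F(\mathcal L_Z)$.

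Since $f(0)\neq0$ for all $f\in\Pi$, we have $k\in\mathcal L_Z$. Thus $X\in\cS_Z^\perp$, and $\cS_Z$ is compactless by Theorem \ref{Crit}. For $g\in\Pi$, consider the graded $T$-module $(k[z]/(g))[u^{\pm1}]$, on which $t$ acts as $u^{-1}z$ and the generators other than $u$ and $t$ act as zero. It lies in $\mathcal L_Z$ if and only if $g\notin Z$. Hence the $\cS_Z$ are pairwise distinct.

(3) Let $B$ be an algebra of dimension at most three. If $B$ is local, then it is either a field, or has residue field $k$ and a radical of dimension at most two. In the second case the radical has square zero or $B$ is generated by one element. So $B$ is commutative.

If $B$ is not local, it has an idempotent $e\neq0,1$. If $e$ is central, then $B$ is a product of algebras of dimension at most two, and so is commutative. Otherwise the Peirce decomposition has exactly three nonzero pieces, each of dimension one, and $B$ is the path algebra of $\bullet\to\bullet$. All these cases are covered by \cite[Corollary 3.7]{HS}.
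\end{proof}
\end{thm}

\section{Towards general local algebras}\label{Sec4}
Proposition \ref{Cube} does not require monomial relations, and it can apply on a dense open subset of a family. Let $V$ be the span of $x$ and $y$. The local algebras with residue field $k$ and Hilbert function $(1,2,2)$ are the algebras
\[A_W=k\langle x,y\rangle/\big(W+(x,y)^3\big),\]
where $W$ runs through the Grassmannian of planes in $V\otimes V$.

\begin{thm}\label{Generic}
Let $k$ be algebraically closed. For all $W$ in a dense open subset of the Grassmannian, $\cD(A_W)$ has a compactless smashing subcategory.
\begin{proof}
The bilinear forms on $V$ which vanish on $W$ define a line in $\mathbb P(V^*\otimes V^*)=\mathbb P^3$. The forms of rank one make up a smooth quadric, and the forms $\alpha\otimes\alpha$ make up a conic on it. A general line meets the quadric in exactly two points $\alpha\otimes\beta$ and $\alpha'\otimes\beta'$, and misses the conic. Since the line is not contained in the quadric, both $(\alpha,\alpha')$ and $(\beta,\beta')$ are bases of $V^*$.

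Using these two forms as coordinates on $(A_W)_2$, the product of $v,w\in V$ is
\[vw=\big(\alpha(v)\beta(w),\ \alpha'(v)\beta'(w)\big).\]
Choose $p,q\in V$ with $\alpha(p)=\beta(q)=1$ and $\alpha'(p)=\beta'(q)=0$. Then $pq\neq0$, $vq=\alpha(v)pq$ and $pw=\beta(w)pq$. So $vq\otimes pw=\alpha(v)\beta(w)\,pq\otimes pq$ depends linearly on $vw$, and $(p,q)$ is admissible. The two kernels in Proposition \ref{Cube} are $\ker\alpha$ and $\ker\beta$. They differ because the line misses the conic. Now apply Theorem \ref{Crit}.
\end{proof}
\end{thm}

\begin{exmp}
By Lemma \ref{Retract}, every ring having $\Lambda$ as a retract is a counterexample.
\begin{enumerate}
\item The trivial extension $\Lambda\ltimes\Lambda^*$ is a local symmetric algebra of dimension eight whose derived category has a compactless smashing subcategory.
\item Let $C$ be the multiplicative monoid $\{0,1,x,y,yx\}\subseteq\Lambda$. Its monoid algebra is $kC\cong\Lambda\times k$, which has $\Lambda$ as a retract because $\Lambda$ is augmented. So, in the setting of representations of small categories \cite{AS,HS}, the conjecture fails over every field for a category with one object and five morphisms.
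\end{enumerate}
\end{exmp}

\begin{rem}
The dichotomy of Theorem \ref{ThmB} does not extend to all local algebras. Let $G$ be a finite $p$-group and let $k$ have characteristic $p$. Then $\Loc(k)=\cD(kG)$, so every localizing subcategory is a tensor ideal. Since $kG\otimes M$ is a sum of shifts of $kG$, every nonzero localizing subcategory is the whole category, and the stable conjecture holds.

We do not know whether Theorem \ref{ThmB} holds for all finite dimensional local monomial algebras. We also do not know whether $\Lambda$ is the only counterexample of dimension four.
\end{rem}

\end{document}
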